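\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\R}{\mathbb{R}}
\newcommand{\boA}{\mathcal{A}}
\newcommand{\boC}{\mathcal{C}}
\newcommand{\boD}{\mathcal{D}}
\newcommand{\boP}{\mathcal{P}}
\newcommand{\boT}{\mathcal{T}}
\newcommand{\dd}{\mathrm{d}}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thm*}{Theorem}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}

\title{Uniqueness of constant mean curvature graphs over arbitrary plane domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that, for $H>0$, the Dirichlet problem for the constant mean curvature
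equation has at most one solution on every domain of $\R^2$. No regularity of
the domain is assumed, and no growth condition on the boundary values or on the
solutions. We also show that uniqueness fails on slabs of $\R^n$ for every
$n\ge3$.
\end{abstract}

\section*{Introduction}

A function $u$ on a domain $\Omega\subset\R^2$ has a graph of constant mean
curvature $H>0$, with respect to the upward normal, when
\begin{equation*}\label{cmc}
\Div\left(\frac{\nabla u}{\sqrt{1+|\nabla u|^2}}\right)=2H.
\tag{CMC}
\end{equation*}
On bounded domains, the Dirichlet problem for this equation was studied by
J.~Serrin \cite{Se} and J.~Spruck \cite{Sp}, and uniqueness for continuous data
follows from the maximum principle. Solutions on unbounded domains were
constructed by P.~Collin \cite{Co} and R.~L\'opez \cite{Lo1,Lo2}.

On an unbounded domain, the general uniqueness theorems restrict the growth of
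the difference of two solutions. V.~M.~Miklyukov \cite{Mi} and J.-F.~Hwang
\cite{Hw} treat bounded differences, and P.~Collin and R.~Krust \cite{CK} show
that a non-zero difference grows at least logarithmically. L.~Mazet \cite{Ma1}
deduced uniqueness on domains lying between two graphs when the local
oscillation of the data is controlled. In \cite{Ma2} he proved that the
solutions of Collin and L\'opez on strips are unique, however fast their data
grow.

We show that none of these hypotheses is needed: \emph{two solutions of
\eqref{cmc} that agree on the boundary of a plane domain are equal}
(Theorem~\ref{main}). This is false for $H=0$, as linear functions on a
half-plane show. It is also false in every dimension $n\ge3$, even on a slab and
for data of the kind considered by L\'opez (Theorem~\ref{slab}).

The uniqueness proof has two steps. The first is a height estimate: the region
enclosed between two solutions contains no vertical curtain that is both long
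and tall. The reason is that this flat region behaves, in a spectral sense, like
a mean convex $3$-manifold of positive scalar curvature. We can then use the
stable minimal surface method of R.~Schoen and S.-T.~Yau \cite{SY} and of
M.~Gromov and H.~B.~Lawson \cite{GL}. The second step concerns the difference of
the flux fields of the two solutions, which is also the main tool in
\cite{CK,Ma2}. Its flow preserves area. The height estimate makes its orbits
escape so slowly that the plane has no room for them.

Section~\ref{results} contains the statements. The height estimate is proved in
Section~\ref{prelim}, and uniqueness in Section~\ref{plane}.
Section~\ref{counter}, which is independent of the two preceding ones, gives the
examples in higher dimension.

\section{The Dirichlet problem on unbounded domains}\label{results}

\subsection{The results}

We first recall the theorem that we extend. The numbers $h_t(H)<1/(2H)$ and
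$\rho_t(H)$, $t>0$, are the half-width and the boundary radius of the neck of a
nodoid of mean curvature $H$.

\begin{thm*}[L.~Mazet, \cite{Ma2}]
Let $\Omega=\R\times(-l,l)$ and let $f:\R\to\R$ be continuous. Suppose either
that $l=1/(2H)$ and $f$ is convex, or that $l=h_t(H)$ and a circle of radius
$\rho_t(H)$ can roll under the graph of $f$, touching each of its points. Then
\eqref{cmc} has only one solution with $u(x,\pm l)=f(x)$.
\end{thm*}

Our main result is the following comparison principle.

\begin{thm}\label{main}
Let $H>0$ and let $\Omega$ be any open subset of $\R^2$. Let $u$ and $v$ be
solutions of \eqref{cmc} on $\Omega$ such that
\begin{equation}\label{bdry}
\limsup_{p\to q}\,(u-v)(p)\le0
\end{equation}
at every $q\in\partial\Omega$. Then $u\le v$ on $\Omega$. In particular, two
solutions with the same continuous boundary values coincide.
\end{thm}

Here $\partial\Omega$ is the boundary in $\R^2$, so nothing is assumed at
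infinity. The case $H<0$ follows by changing signs. The second result shows that
the dimension cannot be raised.

\begin{thm}\label{slab}
Let $n\ge3$, $H>0$ and $0<l<1/(nH)$. For every large enough $R$ there is a
continuous function $g:\R^{n-1}\to\R$, whose graph is touched from below at each
point by a ball of radius $R$, with the following property. The equation
$\Div\big(\nabla u/\sqrt{1+|\nabla u|^2}\big)=nH$ has two distinct solutions on
$\R^{n-1}\times(-l,l)$ that are continuous up to the boundary and equal to $g$
on both boundary hyperplanes.
\end{thm}

The limiting width $l=1/(nH)$ in dimension $n\ge3$ is not treated here.

\subsection{Notation}

After a dilation, we assume in all the proofs that the right-hand side of the
equation is $1$. Solutions are smooth, and we write
$$
W_u=\sqrt{1+|\nabla u|^2},\qquad X_u=\frac{\nabla u}{W_u},\qquad
N_u=\Big(-X_u,\frac1{W_u}\Big).
$$
The equation reads $\Div X_u=1$. Since $|X_u|<1$, the divergence theorem on a
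large disk shows that it has no solution on the whole plane. The vertical
coordinate is $z$, and the upward normal $N_u$ is regarded as a vector field on
$\Omega\times\R$ independent of $z$.

For a hypersurface with unit normal $\nu$, we denote by $h$ the tangential
divergence of $\nu$. On the boundary of a region we always take the outer
normal, so that $h>0$ for a ball. Along the graph of a solution, the region
below has $h=-1$ and the region above has $h=1$.

\section{Preliminaries}\label{prelim}

\subsection{Weighted stable hypersurfaces}

The next two lemmas are a weighted form of the radius estimate of Schoen and Yau
\cite{SY}. Such forms are familiar in the study of spectral curvature bounds
(see for instance \cite{CS}). We give the proofs because the coefficients
matter.

\begin{lem}\label{descent}
Let $\phi$ and $q$ be smooth functions on a Riemannian manifold, with
$-\Delta\phi-\frac12|\nabla\phi|^2\ge q$. Let $S$ be a two-sided hypersurface,
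with second fundamental form $A$, which is a stable critical point of
$\int_Se^\phi$. Then, for every $\eta$ compactly supported in the interior of
$S$,
$$
2\int_S|\nabla_S\eta|^2\ge
\int_S\Big(q+\Ric(\nu,\nu)+|A|^2-\frac12h^2\Big)\eta^2 .
$$
\end{lem}

\begin{proof}
The first and second variation formulas give $h+\partial_\nu\phi=0$ and
$$
\int_Se^\phi|\nabla_S\psi|^2\ge
\int_Se^\phi\big(\Ric(\nu,\nu)+|A|^2-\nabla^2\phi(\nu,\nu)\big)\psi^2 .
$$
Since $\Delta\phi=\Delta_S\phi+h\,\partial_\nu\phi+\nabla^2\phi(\nu,\nu)$, we
have
$$
-\nabla^2\phi(\nu,\nu)\ge q-\frac12h^2+\Delta_S\phi+\frac12|\nabla_S\phi|^2 .
$$
Take $\psi=e^{-\phi/2}\eta$. The lemma follows, because an integration by parts
gives
$$
\int_S\Big(e^\phi|\nabla_S\psi|^2-
\big(\Delta_S\phi+\tfrac12|\nabla_S\phi|^2\big)\eta^2\Big)
=\int_S\Big(2|\nabla_S\eta|^2-
\big|\nabla_S\eta-\tfrac12\eta\nabla_S\phi\big|^2\Big).
$$
\end{proof}

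\begin{lem}\label{radius}
Let $S$ be a compact connected Riemannian surface with non-empty boundary and
Gauss curvature $K$. Suppose that $\lambda>0$ and that
$\int_S(2|\nabla\eta|^2+K\eta^2)\ge\lambda\int_S\eta^2$ whenever $\eta$ vanishes
on $\partial S$. Then every point of $S$ is within distance
$\pi\sqrt{2/\lambda}$ of $\partial S$.
\end{lem}

\begin{proof}
Let $g$ be the positive first Dirichlet eigenfunction of $-2\Delta+K$, and let
$\phi=2\log g$. In the interior of $S$,
$$
-\Delta\phi-\tfrac12|\nabla\phi|^2=-2\Delta g/g\ge\lambda-K.
$$
Let $P\in S$ and $0<r<d(P,\partial S)$. Minimize $\int e^\phi\dd s$ among the
curves from $P$ to the set of points at distance $r$ from $P$. The minimizer is
a smooth stable curve of length $L\ge r$. Along it $\Ric(\nu,\nu)=K$ and
$|A|^2=h^2$. So Lemma~\ref{descent} yields
$2\int_0^L\eta'^2\ge\lambda\int_0^L\eta^2$ when $\eta(0)=\eta(L)=0$. Taking
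$\eta=\sin(\pi s/L)$, we get $L\le\pi\sqrt{2/\lambda}$.
\end{proof}

\subsection{A height estimate}

\begin{prop}\label{height}
Let $u$ and $v$ be solutions of \eqref{cmc} on an open set $\Omega\subset\R^2$,
and let $p_0\in\Omega$. Assume that \eqref{bdry} holds at every
$q\in\partial\Omega$ with $|q-p_0|\le12/H$. If $\gamma$ is a path in $\Omega$
from $p_0$ to a point at distance $8/H$ from $p_0$, then
$$
\min_\gamma u\le\max_\gamma v+\frac8H .
$$
\end{prop}

\begin{proof}
Recall that $2H=1$. We take $p_0=0$ and write $B_r$ for the open ball of $\R^3$
with center $0$ and radius $r$. Suppose that $\min_\gamma u>\max_\gamma v+16$.
After a vertical translation, $u>8$ and $v<-8$ on $\gamma$. By shortening and
perturbing $\gamma$, we may assume that it is a simple polygonal arc in
$\{|p|\le16\}$ from $0$ to a point $p_1$ with $|p_1|=16$.

By Sard's theorem, we can add a small positive constant to $v$, keeping $v<-8$
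on $\gamma$, so that $\nabla u\ne\nabla v$ wherever $u=v$. By \eqref{bdry}, the
set
$$
G=\{(p,z)\in\overline B_{24}\mid p\in\Omega,\ v(p)\le z\le u(p)\}
$$
is then a compact subset of $\Omega\times\R$. The curtain
$\boC=\gamma\times[-8,8]$ lies in $B_{20}\cap\{v<z<u\}$.

Put $\xi=-N_u$, so that
$$
\Div\xi=1,\qquad|\xi|=1 .
$$
On the upper face $\{z=u\}$ of $G$ we have $h=-1=\xi\cdot\nu$. On the lower face
$\{z=v\}$ we have $h=1\ge\xi\cdot\nu$. The same relations hold on all vertical
translates of these faces.

\medskip
\noindent\emph{Step 1. There is a bounded connected smooth open set
$M\supset\boC$, with $\overline M\subset\Omega\times\R$, such that}
\begin{equation}\label{convex}
h\ge\xi\cdot\nu\quad\text{on }\partial M\cap B_{20}.
\end{equation}

We round off the edge where the two faces meet. Let $m$ be a smooth even convex
function such that $m(t)=|t|$ for $|t|\ge1$ and $m''$ is non-increasing on
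$[0,1]$; the standard mollification of $|t|$ will do. For $|t|\le1$,
\begin{equation}\label{mm}
1-|m'(t)|=\int_{|t|}^1m''\le m''(t).
\end{equation}
Let $a=z-u$, $b=v-z$ and
$$
\rho=\frac{a+b}2+\epsilon\,m\Big(\frac{a-b}{2\epsilon}\Big).
$$
Then $\max(a,b)\le\rho\le\max(a,b)+\epsilon$. So
$\{\rho\le0\}\cap\overline B_{24}\subset G$, and $\rho<0$ on $\boC$ for small
$\epsilon$. We claim that, for small $\epsilon$, at every
$P\in\{\rho=0\}\cap\overline B_{24}$ we have $\nabla\rho\ne0$ and
$h\ge\xi\cdot\nu$.

If $|a-b|\ge2\epsilon$ at $P$, then $\rho$ agrees there with $a$ or with $b$ to
second order, and the claim holds. Otherwise $|a|,|b|\le3\epsilon$ at $P$. For
small $\epsilon$, the point $P$ then lies in a fixed compact set $G'\subset G$
on which $\nabla u\ne\nabla v$, that is, on which $\nabla a$ and $\nabla b$ are
linearly independent. On $G'\times[0,1]$ define
$g_\theta=\theta\nabla a+(1-\theta)\nabla b$ and
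$$
F(P,\theta)=\frac{\tr_{g_\theta^\perp}
\big(\theta\nabla^2a+(1-\theta)\nabla^2b\big)-\xi\cdot g_\theta}{|g_\theta|}.
$$
This function is smooth. The relations on the translates of the faces say that
$F(P,1)=0$ and $F(P,0)\ge0$. Hence $F\ge-2C\min(\theta,1-\theta)$ for some $C>0$
independent of $\epsilon$.

Evaluate $m'$ and $m''$ at $(a-b)/(2\epsilon)$ and take $\theta=(1+m')/2$. Then
$\nabla\rho=g_\theta\neq0$ and
$$
h-\xi\cdot\nu=F(P,\theta)+
\frac{m''}{4\epsilon}\,\frac{|(\nabla a-\nabla b)^\top|^2}{|g_\theta|},
$$
where $\top$ is the projection onto $g_\theta^\perp$. The last quotient has a
positive lower bound $c_0$ on $G'\times[0,1]$, because $\nabla a-\nabla b$ is
never parallel to $g_\theta$. Since $2\min(\theta,1-\theta)=1-|m'|$,
inequality~\eqref{mm} gives $h-\xi\cdot\nu\ge(c_0/(4\epsilon)-C)\,m''$. This
proves the claim.

Finally, let $\chi\ge0$ be a smooth function vanishing exactly on
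$\overline B_{20}$. By the claim and by Sard's theorem for $\rho/\chi$, for
almost every large $\tau$ the set $\{\rho+\tau\chi<0\}\cap B_{24}$ is smooth and
has its closure in $G\cap B_{24}$. We take for $M$ its component containing
$\boC$.

\medskip
\noindent\emph{Step 2. There is a smooth function $\phi$ on $\overline M$ such
that}
\begin{equation}\label{weight}
-\Delta\phi-\frac12|\nabla\phi|^2\ge\frac13\ \text{ in }M,\qquad
h+\partial_\nu\phi>0\ \text{ on }\partial M\cap B_{20}.
\end{equation}

For $f\in C^1(\overline M)$, the divergence theorem gives
$$
\int_M2|\nabla f|^2+\int_{\partial M}(\xi\cdot\nu)f^2
=\int_M\big(2|\nabla f|^2+2f\,\xi\cdot\nabla f+f^2\big)\ge\frac12\int_Mf^2 .
$$
So the first eigenvalue $\lambda$ of the Robin problem
$$
-2\Delta f=\lambda f\ \text{ in }M,\qquad
2\partial_\nu f+(\xi\cdot\nu-\mu)f=0\ \text{ on }\partial M
$$
is at least $1/2$ when $\mu=0$. It depends continuously on $\mu$, so we can fix
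$\mu>0$ with $\lambda\ge1/3$. The first eigenfunction $f$ is smooth on
$\overline M$, and it is positive there by the maximum principle and Hopf's
lemma. The function $\phi=2\log f$ satisfies
$-\Delta\phi-\frac12|\nabla\phi|^2=\lambda$ and
$\partial_\nu\phi=\mu-\xi\cdot\nu$. With \eqref{convex}, this gives
\eqref{weight}.

\medskip
\noindent\emph{Step 3. A Plateau problem.}

Give $\overline M$ the metric $e^\phi g_{\mathrm{eucl}}$. The area of a surface
becomes $\int e^\phi$, and \eqref{weight} says that $\partial M\cap B_{20}$ is
strictly mean convex. Let $\Gamma=\partial\boC$. By the compactness theorem for
integral currents \cite{Si}, there is a current $T$ of least mass in this metric
among the integral $2$-currents supported in $\overline M$ with boundary
$\Gamma$.

We use two known facts. First, the support of a varifold of codimension one
that minimizes area to first order in a manifold with boundary contains no
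strictly mean convex boundary point \cite[Theorem~1]{Wh}. Applied in
$\overline M\setminus\Gamma$, this shows that $\spt T$ misses
$\partial M\cap B_{20}$. Second, by interior regularity in codimension one
\cite[\S37]{Si}, in $M\setminus\Gamma$ the current $T$ is a smooth embedded
oriented surface with locally constant multiplicity. This surface is stable for
$\int e^\phi$. From now on all quantities are Euclidean again.

The function $\Psi(p,z)=|p|^2-64+iz$ has negative real part on the vertical side
of $\Gamma$ over $0$, and positive real part on the side over $p_1$. Its
imaginary part is $8$ on the top and $-8$ on the bottom. Hence
$\int_\Gamma\dd\arg\Psi=\pm2\pi$. By Stokes' theorem, $\Psi$ must vanish at some
$P\in\spt T$. This point lies on the circle $\{|p|=8,\ z=0\}$, so the open ball
with center $P$ and radius $8$ lies in $B_{20}\setminus\Gamma$.

Since $\pi\sqrt6<8$, we can choose $r\in(\pi\sqrt6,8)$ such that the sphere with
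center $P$ and radius $r$ is transverse to $\spt T$. Let $S$ be the component
through $P$ of the part of $\spt T$ in the corresponding closed ball. It is a
smooth compact surface. Its boundary is not empty, since otherwise we could
remove $S$ from $T$ and decrease the mass. Thus $d_S(P,\partial S)\ge r$.

On the other hand, $|A|^2-\frac12h^2=\frac12|A|^2-K\ge-K$ on $S$. So
Lemma~\ref{descent} and \eqref{weight} give the hypothesis of Lemma~\ref{radius}
with $\lambda=1/3$. Therefore $d_S(P,\partial S)\le\pi\sqrt6$, a contradiction.
\end{proof}

\section{The uniqueness on plane domains}\label{plane}

In this section we prove Theorem~\ref{main}.

\subsection{Preliminaries}

Let $w=u-v$ and suppose that $D=\{w>0\}$ is not empty. Set
$$
Z=X_u-X_v,\qquad\zeta=\frac1{W_v}-\frac1{W_u},\qquad
e=|N_u-N_v|^2=|Z|^2+\zeta^2 .
$$
Then $\Div Z=0$, $|Z|\le2$ and $|\zeta|\le1$. From $|X_u|^2=1-W_u^{-2}$ and
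$X_u\cdot X_v=1-e/2-(W_uW_v)^{-1}$ we obtain
\begin{equation}\label{ident}
Z\cdot\nabla u=\zeta+\frac{W_u}2\,e,\qquad
Z\cdot\nabla v=\zeta-\frac{W_v}2\,e .
\end{equation}
Their difference gives the classical inequality $Z\cdot\nabla w\ge e$ of
\cite{Mi,Hw,CK}. We shall need the two identities separately.

Let $\Phi_t$ be the flow of $Z$. The function $w$ is non-decreasing along its
orbits. By \eqref{bdry}, the set $\{w\ge c\}$ is closed in $\R^2$ for every
$c>0$. As $Z$ is bounded, $\Phi_t$ is therefore defined on $D$ for all $t\ge0$.
It maps $D$ injectively into $D$ and preserves area.

\subsection{Asymptotic behaviour of the orbits}

\begin{lem}\label{slow}
For every $p\in D$, we have $|\Phi_t(p)|=o(\sqrt t)$ as $t\to+\infty$.
\end{lem}

\begin{proof}
Write $p(t)=\Phi_t(p)$, and define
$$
E(t)=\int_0^te(p(s))\,\dd s,\qquad
z(t)=\frac{u(p)+v(p)}2+\int_0^t\zeta(p(s))\,\dd s .
$$
Then $|p'|^2+z'^2=E'$. By \eqref{ident},
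\begin{equation}\label{margin}
u(p(t))\ge z(t)+\frac{E(t)}2,\qquad v(p(t))\le z(t)-\frac{E(t)}2 .
\end{equation}

If $E$ is bounded, the Cauchy--Schwarz inequality gives
$|p(t)-p(t_0)|^2\le t\,(E(+\infty)-E(t_0))$ for $t\ge t_0$. The lemma follows by
taking $t_0$ large. We may thus assume that $E\to+\infty$, and also that the
orbit is unbounded.

Fix $t_0$ with $E(t_0)\ge32$. Let $t_{k+1}$ be the first time after $t_k$ such
that $|p(t_{k+1})-p(t_k)|=16$. Put $\tau_k=t_{k+1}-t_k\ge8$ and $E_k=E(t_k)$,
and let $o_k$ be the oscillation of $z$ on $[t_k,t_{k+1}]$. We apply
Proposition~\ref{height} to this piece of the orbit. With \eqref{margin}, it
gives $E_k-o_k\le16$, so that
$$
o_k\ge E_k/2 .
$$
We also have $o_k^2\le\tau_k(E_{k+1}-E_k)$ and $o_k\le\tau_k$. Hence
$$
\frac1{\tau_k}\le\min\left(\frac{4(E_{k+1}-E_k)}{E_k^2},\frac2{E_k}\right)
\le8\left(\frac1{E_k}-\frac1{E_{k+1}}\right).
$$
For the last inequality, use the first term of the minimum if $E_{k+1}\le2E_k$
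and the second otherwise.

It follows that $\sum_k1/\tau_k\le8/E(t_0)$. By the Cauchy--Schwarz inequality,
$k^2\le8(t_k-t_0)/E(t_0)$. For $t\in[t_k,t_{k+1}]$ we have
$|p(t)-p(t_0)|\le16(k+1)$, and so
$$
\limsup_{t\to+\infty}\frac{|p(t)|}{\sqrt t}\le16\sqrt{\frac8{E(t_0)}} .
$$
We conclude by letting $t_0\to+\infty$.
\end{proof}

\subsection{End of the proof of Theorem \ref{main}}

There is a point $p\in D$ with $\nabla w(p)\ne0$. Otherwise $w$ would be a
positive constant on a component of $D$. By \eqref{bdry} this component would be
both open and closed in $\R^2$, whereas there is no solution on the whole plane.

At such a point $e(p)>0$, so $w(\Phi_1(p))>w(p)$. Choose a closed disk
$B\subset D$ around $p$ with $\min_{\Phi_1(B)}w>\max_Bw$. Then $\Phi_k(B)$ is
disjoint from $B$ for every integer $k\ge1$. By injectivity, the sets
$\Phi_k(B)$ are pairwise disjoint.

By Lemma~\ref{slow} and Egorov's theorem, $|\Phi_k|/\sqrt k$ tends to $0$
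uniformly on a subset $B'\subset B$ of positive area $|B'|$. The sets
$\Phi_1(B'),\dots,\Phi_k(B')$ then lie in a disk of area $o(k)$. But they are
disjoint and their total area is $k|B'|$. This contradiction shows that $D$ is
empty. \qed

\begin{rem*}
Theorem~\ref{main} remains true if $H$ is a smooth positive function on $\Omega$
with $\inf(H^2-|\nabla H|)>0$. In the proof of Proposition~\ref{height}, take
$\xi=-2HN_u$. One still has $h=\xi\cdot\nu$ on the upper face and
$h\ge\xi\cdot\nu$ on the lower one, and
$\Div\xi-\frac12|\xi|^2\ge2(H^2-|\nabla H|)$. Only the numerical constants
change.
\end{rem*}

\section{The non-uniqueness on slabs}\label{counter}

We now prove Theorem~\ref{slab}. The equation is $\Div X_u=1$, and $0<l<1$. A
solution can be extended so as not to depend on additional variables, so it is
enough to work in
$$
\Omega=\{(x,y,s)\in\R^3\mid|y|<l\}.
$$
The slab contains a tube parallel to the $s$-axis that carries solutions with
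the same infinite boundary values but different fluxes along the axis. We shall
choose finite data on $\partial\Omega$ that imitate these infinite values more
and more closely as $s\to+\infty$.

\subsection{Preliminaries}

For $r>l$, let $\psi_r(y)=\sqrt{r^2-y^2}-\sqrt{r^2-l^2}$. For $0<c\le l$,
consider the following subsets of the strip $\{|y|<l\}$ of the $(x,y)$-plane:
$$
Q^+=\{|x|>c+\psi_1(y)\},\qquad
Q^-=\{|x|<c,\ |y|>l+\sqrt{1-c^2}-\sqrt{1-x^2}\}.
$$
Removing their closures from the strip leaves a quadrilateral $Q$ with vertices
$(\pm c,\pm l)$, bounded by arcs of unit circles. It has two convex sides
$A_1,A_2$ of length $a$, adjacent to $Q^+$. It has two concave sides $B_1,B_2$
of length $b$, adjacent to $Q^-$.

The quantity $2a-2b-|Q|$ tends to $a+\sin a>0$ as $c\to0$, and it is negative
for $c=l$. We fix $c\in(0,l)$ such that
\begin{equation}\label{balance}
2a-2b=|Q|.
\end{equation}

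\begin{lem}\label{spruck}
There is a solution $u_0$ on $Q$ that tends to $+\infty$ on the open sides $A_i$
and to $-\infty$ on the open sides $B_i$.
\end{lem}

\begin{proof}
The arcs $B_i$ are shorter than half-circles. The domain obtained by reflecting
them in their chords lies in a disk of radius $c+l<2$, on which a hemisphere
gives a bounded solution. So Spruck's theorem applies (\cite{Sp}; see also
\cite{EM}). It states that $u_0$ exists if \eqref{balance} holds and if
$$
2\alpha<\ell+\boA,\qquad2\beta<\ell-\boA
$$
for every simple polygon $\boP\ne\partial Q$ in $\overline Q$ whose sides are
arcs of unit circles joining vertices of $Q$. Here $\ell$ is the length of
$\boP$, $\boA$ is the area it encloses, and $\alpha$ and $\beta$ are the total
lengths of the $A_i$ and of the $B_i$ that it contains.

The only such arcs in $\overline Q$ that join two vertices with the same $y$ are
the $B_i$. So $\boP$ has at least two sides going from $y=-l$ to $y=l$, each of
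length at least $a$. Thus $\ell\ge\beta+2a$. Since two diagonals would meet,
$\boP$ does not contain both $A_i$. Hence $2\alpha\le2a<\ell+\boA$. Finally, by
\eqref{balance},
$$
2\beta+\boA<\beta+2b+|Q|=\beta+2a\le\ell .
$$
\end{proof}

On the tube $Q\times\R$, define $U_\pm(x,y,s)=\sqrt2\,u_0(x,y)\pm s$. Then
\begin{equation}\label{tilt}
X_{U_\pm}=\Big(X_{u_0},\ \pm\frac1{\sqrt2\,W_{u_0}}\Big),
\end{equation}
so $U_+$ and $U_-$ are solutions.

For small $\delta>0$, let $Q_\delta$ be the set of points of $Q$ at distance
more than $\delta$ from $\partial Q$, and let $\nu$ be its outer normal. Let
$Q^\pm_\delta$ be the set of points of $Q^\pm$ at distance at least $\delta$
from $Q$.

At each vertex, the two sides of $Q$ and the line $y=\pm l$ are pairwise
transverse. We can therefore remove arcs of length $O(\delta)$ from the ends of
each side so that the following holds. The normal segments of length $2\delta$
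centered on the remaining arc lie in the strip and join $\partial Q_\delta$ to
$Q^+_\delta$ (for $A_i$) or to $Q^-_\delta$ (for $B_i$). We denote by $A^\delta$
and $B^\delta$ the corresponding sets of end points in $\partial Q_\delta$. They
cover $\partial Q_\delta$ up to a set of length $O(\delta)$.

\begin{lem}\label{flux}
There is a constant $C$, depending only on $l$, such that the following holds
for small $\delta$. Let $J$ be an interval of length $1$, let $M\in\R$, and let
$u$ be a solution on $\Omega$.
\begin{enumerate}
\item If $u\ge M+1$ on $Q_\delta^+\times J$, then
$\int_{(A^\delta\times J)\cap\{u\le M\}}(1-X_u\cdot\nu)\le C\delta$.
\item If $u\le-M-1$ on $Q_\delta^-\times J$, then
$\int_{(B^\delta\times J)\cap\{u\ge-M\}}(1+X_u\cdot\nu)\le C\delta$.
\item $\int_{A^\delta}(1-X_{u_0}\cdot\nu)+
\int_{B^\delta}(1+X_{u_0}\cdot\nu)\le C\delta$.
\end{enumerate}
\end{lem}

\begin{proof}
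For each side, consider the product with $J$ of the union of the normal
segments. This box has volume $O(\delta)$, and its four thin faces have area
$O(\delta)$. Extend $\nu$ to the box so that it is constant along the segments.
Then $\Div\nu$ is bounded, and
$$
\nabla u\cdot(X_u\pm\nu)\ge\frac{|\nabla u|^2}{W_u}-|\nabla u|\ge-1.
$$
Let $\eta$ be smooth, with $-2\le\eta'\le0$, equal to $1$ on $(-\infty,M]$ and
to $0$ on $[M+1,+\infty)$. We use the field $\eta(u)(X_u-\nu)$ in the first case
and the field $-\eta(-u)(X_u+\nu)$ in the second. The field has norm at most
$2$, its divergence is bounded above by a constant, and it vanishes on the face
contained in $Q_\delta^\pm\times J$. On the opposite face, the outer normal of
the box is $-\nu$. The divergence theorem gives the first two statements.

For the third, argue in the same way with $u=u_0$ and
$M=\max_{\partial Q_\delta}|u_0|$. Stop the segments just before they reach
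$\partial Q$, where $u_0\ge M+1$ (near $A_i$) or $u_0\le-M-1$ (near $B_i$).
\end{proof}

\subsection{Upper and lower bounds}

We use solids of $\R^4$ as barriers. By comparison of mean curvatures, a solid
lying below the graph of a solution cannot touch the interior of the graph at a
smooth point where the solid has $h<-1$. A solid lying above cannot do so at a
point where it has $h<1$.

Fix $r\in(l,1)$, and $R>1$ so large that $-1/r+2/(R-1)<-1$. The solid
$$
\boT=\{|y|\le l,\ |(x,s,z)|\le R-\psi_r(y)\}
$$
then has $h<-1$ on its curved face. It plays the part of the nodoid in
\cite{Lo1}. For a continuous function $f$ of $q=(x,s)\in\R^2$, put
$$
\hat f(q)=\max_{|q'-q|\le R}\Big(f(q')+\sqrt{R^2-|q'-q|^2}\Big).
$$
This function is continuous, and its graph is touched from below at each point
by a ball of radius $R$. Let $\boD(f)$ be the set of solutions on $\Omega$ that
are continuous on $\overline\Omega$ and satisfy $u(x,\pm l,s)=\hat f(x,s)$. From
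now on, constants depend only on $l$ and $R$.

\begin{lem}\label{perron}
Let $f$ be continuous.
\begin{enumerate}
\item Every $u\in\boD(f)$ satisfies
$f(q)\le u(x,y,s)\le R+\max_{|q'-q|\le R+4}f(q')$.
\item If $f$ is even in $s$, then $\boD(f)$ contains a function even in $s$.
\item If $f_k\to f$ locally uniformly and $u_k\in\boD(f_k)$, then a subsequence
of $(u_k)$ converges locally uniformly to an element of $\boD(f)$.
\end{enumerate}
\end{lem}

\begin{proof}
We follow Perron's method, as in \cite{Co,Lo1}. It rests on the solvability of
the Dirichlet problem on small balls and on the interior gradient estimate
\cite[Chapter~16]{GT}.

Consider the translates of $\boT$ centered at the points $(x,0,s,f(x,s))$. The
top of their union is the graph of a continuous function $\underline u\ge f$,
equal to $\hat f$ on $\partial\Omega$. Since one of the solids touches this graph
from below at each point, $\underline u$ is a subsolution. Raising each solid
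from far below shows that every $u\in\boD(f)$ satisfies $u\ge\underline u$.

A ball of radius $4$ in $\R^4$ has $h=3/4$. Lower such a ball onto the graph of
a continuous subsolution that is at most $\hat f$ on $\partial\Omega$. The first
contact lies over $\partial\Omega$. Indeed, near an interior contact we could
lift the subsolution to a solution, and a vertical translate of the ball would
touch that solution from above. Balls centered over points of $\Omega$ now give
the upper bound in (1) for all these subsolutions. Balls that enter
$\overline\Omega\times\R$ only to a small depth $\epsilon$ bound them, near the
boundary points over $q$, by
$\max_{|q'-q|\le C\sqrt\epsilon}\hat f(q')+C\sqrt\epsilon$.

The supremum of these subsolutions is therefore an element of $\boD(f)$. It is
even in $s$ if $f$ is. All the barriers depend locally and continuously on $f$,
so (3) follows from the interior estimates.
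\end{proof}

\begin{lem}\label{walls}
There is a constant $C_1$ such that the following holds for small $\delta$. Let
$u\in\boD(f)$, let $L,s_0\in\R$, and let
$I=\{s\mid|s-s_0|\le C_1\delta^{-1/2}\}$.
\begin{enumerate}
\item If $f\ge L$ on $\{|x|\ge c+R+\delta/C_1,\ s\in I\}$, then
$u\ge L-C_1\delta^{-1/2}$ on $Q_\delta^+\times\{s_0\}$.
\item If $f\le-L$ on $\{|x|\le c+R-\delta/C_1,\ s\in I\}$, then
$u\le-L+C_1\delta^{-1/2}$ on $Q_\delta^-\times\{s_0\}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\sigma$ be a small fixed multiple of $\delta$, and $\kappa$ a small fixed
multiple of $\sigma$. The constant $C_1$ is chosen last. Write
$d^2=(s-s_0)^2+(z-z_0)^2$, where $z_0$ is a parameter.

For (1), by symmetry we consider only $x>0$. We use the solid
$$
\{|y|\le l,\ \ c+\sigma+\psi_{1-\sigma}(y)+\kappa d^2\le x\le c+R+1\}.
$$
On it $\kappa d^2$ is bounded. Hence $d=O(\delta^{-1/2})$, and both
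$|\nabla(\kappa d^2)|^2$ and $\nabla^2(\kappa d^2)$ are $O(\kappa)$. The curved
face therefore has $h=-1/(1-\sigma)+O(\kappa)<-1$.

Over the flat faces we have $u\ge L$. For $y=\pm l$ this is because
$\hat f(x,s)\ge f(x+R,s)$, and for $x=c+R+1$ it is because $u\ge f$. When $z_0$
increases from $-\infty$, the first contact with the graph is on a flat face. So
it occurs for some $z_0\ge L-O(\delta^{-1/2})$. Since
$\psi_{1-\sigma}=\psi_1+O(\sigma)$, the slice $d=0$ of the solid covers the
points of $Q_\delta^+$ with $0<x\le c+R+1$, and $u\ge z_0$ there. For larger $x$
we use $u\ge f$.

For (2), we consider only $y>0$ and use the solid defined by $|x|\le c-\sigma$
and
$$
l+\sqrt{(1+\sigma)^2-(c-\sigma)^2}-\sqrt{(1+\sigma)^2-x^2}+\kappa d^2\le y\le l .
$$
As before, $d=O(\delta^{-1/2})$ on it, and its curved face has
$h=1/(1+\sigma)+O(\kappa)<1$. Over its flat face, $u=\hat f\le-L+R$. Its slice
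$d=0$ covers $Q_\delta^-\cap\{y>0\}$. We conclude by decreasing $z_0$ from
$+\infty$.
\end{proof}

\subsection{End of the proof of Theorem \ref{slab}}

Let $j_0$ be a large integer. For $j\ge0$, set
$$
\delta_j=(j+j_0)^{-3/2},\qquad
M_j=j+2+\sqrt2\,\sup_{Q_{\delta_j}}|u_0| .
$$
Thus $|U_\pm|\le M_j-1$ on $\overline{Q_{\delta_j}}\times[j,j+1]$. The exponent
$3/2$ serves two purposes. The sum $\sum_j\delta_j$ is $O(j_0^{-1/2})$, and the
intervals
$$
I_j=[\,j-C_1\delta_j^{-1/2},\ j+1+C_1\delta_j^{-1/2}\,]
$$
form a locally finite family. We can therefore choose a positive even continuous
function $\Lambda$ such that $\Lambda\delta_j/C_1\ge M_j+1+C_1\delta_j^{-1/2}$ on
$I_j$ for every $j$. We define
$$
f(x,s)=\Lambda(s)\,(|x|-c-R),\qquad g=\hat f,
$$
and we show that $\boD(f)$ has at least two elements.

For an integer $k>2(R+4)$, let $f_k^\pm=f\pm m_k\max(|s|-k/2,0)$ with $m_k>0$.
Choose $u_k\in\boD(f_k^+)$ and $v_k\in\boD(f_k^-)$, both even in $s$. By
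Lemma~\ref{perron}, we can take $m_k$ so large that
\begin{equation}\label{far}
u_k\ge M_{k-1}\quad\text{and}\quad v_k\le-M_{k-1}\quad\text{on }Q\times\{k\}.
\end{equation}
Since $f_k^-\le f\le f_k^+$, Lemma~\ref{walls} gives, for every $j$,
\begin{equation}\label{sides}
\begin{aligned}
u_k&\ge M_j+1&&\text{on }Q^+_{\delta_j}\times[j,j+1],\\
v_k&\le-M_j-1&&\text{on }Q^-_{\delta_j}\times[j,j+1].
\end{aligned}
\end{equation}

Let $\chi$ be smooth and non-decreasing, equal to $0$ on $(-\infty,-1]$ and to
$1$ on $[0,+\infty)$. On $Q\times\R$ consider the fields
$$
V^+=\chi(U_+-u_k)\,(X_{U_+}-X_{u_k}),\qquad
V^-=\chi(v_k-U_-)\,(X_{v_k}-X_{U_-}).
$$
They have norm at most $2$. Their divergence is non-negative, because
$(X_u-X_v)\cdot\nabla(u-v)\ge0$ for any two functions $u$ and $v$. We estimate
their outward flux through the boundary of
$\bigcup_{j<k}Q_{\delta_j}\times[j,j+1]$.

\begin{itemize}
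\item On the end $s=k$, both fields vanish by \eqref{far}.
\item On $A^{\delta_j}\times[j,j+1]$, the field $V^+$ vanishes unless
$u_k\le M_j$, and $V^+\cdot\nu\le1-X_{u_k}\cdot\nu$. Also
$V^-\cdot\nu\le1-X_{u_0}\cdot\nu$ by \eqref{tilt}. By \eqref{sides} and
Lemma~\ref{flux}, both fluxes are at most $C\delta_j$.
\item On $B^{\delta_j}\times[j,j+1]$, the field $V^-$ vanishes unless
$v_k\ge-M_j$, and $V^-\cdot\nu\le1+X_{v_k}\cdot\nu$. Also
$V^+\cdot\nu\le1+X_{u_0}\cdot\nu$. Again both fluxes are at most $C\delta_j$.
\item The rest of the lateral boundary and the steps at $s=1,\dots,k-1$ have
total area at most $C\sum_j\delta_j$.
\end{itemize}

By the divergence theorem, the flux of each field entering through the base
$Q_{\delta_0}\times\{0\}$ is at most $Cj_0^{-1/2}$. On the base, the
$s$-components of $X_{u_k}$ and $X_{v_k}$ vanish by evenness, and those of
$X_{U_\pm}$ are given by \eqref{tilt}.

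By Lemma~\ref{perron}, along a subsequence $u_k\to u$ and $v_k\to v$, with
$u,v\in\boD(f)$. Adding the two flux inequalities and passing to the limit, we
obtain
$$
\int_{Q_{\delta_0}\times\{0\}}
\frac{\chi(\sqrt2\,u_0-u)+\chi(v-\sqrt2\,u_0)}{\sqrt2\,W_{u_0}}
\le2Cj_0^{-1/2},
$$
where $C$ does not depend on $j_0$. If $u=v$, the numerator is at least $1$
everywhere. This is impossible for large $j_0$, since
$\int_{Q_{\delta_0}}W_{u_0}^{-1}$ tends to $\int_QW_{u_0}^{-1}>0$. So, for such a
$j_0$, the functions $u$ and $v$ are distinct solutions with boundary value $g$.
\qed

\end{document}
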